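\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\CT}{{\rm CT}}
\newcommand{\SI}{{\rm SI}}
\newcommand{\mC}{{\rm mC}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}

\begin{document}

\title{Positive product formulas for the $N$-particle conical functions and Macdonald polynomials near the free coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
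\maketitle

\begin{abstract}
The Heckman-Opdam functions of type $A_{N-1}$ and the Macdonald polynomials are joint eigenfunctions of $N$-particle Calogero-Moser systems. It is conjectured that they satisfy product formulas with positive measures for all couplings $g>0$. For every $N$ we prove this on an open interval around $g=1$. Specifically, the structure constants of the Macdonald polynomials in $N$ variables with $t=q^g$ are nonnegative for $|g-1|\le\varepsilon_N$, where $\varepsilon_N>0$ depends neither on the partitions nor on $q\in(0,1)$. It follows that the Jack structure constants are nonnegative and that the Heckman-Opdam and multivariate Bessel functions have positive product formulas. Thus $\beta$-addition and $\beta$-multiplication of spectra yield probability measures for all $\beta$ near $2$. The proof rests on a sharp bound, valid for complex $g$, on a constant term attached to a quiver.
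\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the product formula
\be\label{prod}
\phi(g;k,x)\phi(g;k,y)=\int_{C_N}\phi(g;k,z)\,dm_{x,y}(z),\qquad k\in\C^N,\quad x,y\in C_N,
\ee
where $C_N=\{x\in\R^N\mid x_1\ge\dots\ge x_N\}$. Here $\phi$ is the joint eigenfunction of the hyperbolic $N$-particle Calogero-Moser system with coupling $g$, normalized by $\phi(g;k,0)=1$. It is the Heckman-Opdam hypergeometric function of type $A_{N-1}$, multiplied by a plane wave in the center of mass. For every $N$ we show that \eqref{prod} holds with probability measures $m_{x,y}$ when $g$ lies in an interval around the free value $g=1$.

For $N=2$ the function $\phi$ reduces to the conical function, and \eqref{prod} is classical \cite{Koo84}. Halln\"as and Ruijsenaars \cite{HR18} found product formulas of another kind for the conical function and its relativistic generalization, again with explicit positive kernels. For general $N$, positivity in \eqref{prod} was conjectured by R\"osler and Voit \cite{RV04}. The analogous conjecture for Bessel functions is stated in \cite{Ros03}, where a radial version is proved. For Jack polynomials, nonnegativity of the structure constants would follow from Stanley's Conjecture~8.3 in \cite{Sta89}; see \cite{Mic26} for recent work on it. Gorin and Marcus \cite[Conjecture~2.1]{GM20} combine these statements with their common source, a positivity conjecture for Macdonald polynomials. They need them to interpret sums and products of `$\beta$-matrices', $\beta=2g$, as random spectra.

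To state the Macdonald version, let $0<q,t<1$ and let $P_\lambda(u;q,t)$, $\lambda\in C_N\cap\Z^N$, be the monic Macdonald Laurent polynomials in $N$ variables \cite{Mac95}. They diagonalize the relativistic trigonometric system. Define
\be\label{LR}
P_\lambda P_\mu=\sum_\nu c_{\lambda\mu}^\nu(q,t)P_\nu .
\ee
The conjecture is that all $c_{\lambda\mu}^\nu(q,t)$ are nonnegative. For $t=q$ they are the Littlewood-Richardson numbers, denoted simply by $c_{\lambda\mu}^\nu$. Taking $t=q^g$ and $q\to1$ gives the Jack polynomials $P_\lambda^{(g)}$ with parameter $\alpha=1/g$.

For arbitrary $N$ and arbitrary factors, the positivity results in the literature concern special parameters only, as far as we know. They cover $t=q$, the Hall-Littlewood case $q=0$ and its dual $t=0$, and the couplings $g=1/2,1,2$ that come from symmetric spaces; see the account in \cite{GM20}. The general formula of Yip \cite{Yip12} has terms of both signs.

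Our main result is that for each $N$ there exists $\varepsilon_N>0$ such that
\be\label{main}
c_{\lambda\mu}^\nu(q,q^g)\ge0\qquad\text{for all }\lambda,\mu,\nu\in C_N\cap\Z^N,\quad 0<q<1,\quad |g-1|\le\varepsilon_N .
\ee
For a single triple with $c_{\lambda\mu}^\nu>0$, positivity near $g=1$ follows by continuity. The content of \eqref{main} is that one interval serves for all triples and all $q$. This is what is needed to reach \eqref{prod}, which arises when $q\to1$ and the partitions grow like $1/(1-q)$. We do not compute $\varepsilon_N$, and we do not settle the conjectures for all $g>0$. Nor do we address Stanley's stronger assertion about the coefficients of a polynomial in $\alpha$.

The difficulty is that the coefficients at $g\ne1$ are not uniformly close to those at $g=1$. Their ratio contains unbounded factors, namely powers with exponent proportional to $g-1$ of the distances from $(\lambda,\mu,\nu)$ to various faces of the Horn cone. We identify these factors and show that, once they are removed, the ratio is bounded on a fixed \emph{complex} disc around $g=1$. Positivity then follows from Schwarz's lemma.

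The paper is organized as follows. In Section~2 we attach a constant term to any quiver without oriented cycles. We show that it vanishes when there are no semistable representations, cf.~Proposition~\ref{van}. Section~3 contains the uniform bound, Proposition~\ref{bound}, and the resulting positivity for all such quivers, Theorem~\ref{quiv}. The bound is proved by sorting the integration variables into clusters at each scale, in the manner of renormalization theory \cite{Hep66}. Power counting alone gives a bound that is too large, and the results of Section~2 remove the offending clusters. In Section~4 we specialize to a star-shaped quiver and obtain \eqref{main}, cf.~Theorem~\ref{mac}. Section~5 yields \eqref{prod} and its Bessel counterpart, cf.~Theorems~\ref{HO} and~\ref{Bes}. Appendix~A collects what we need about quiver representations, and Appendix~B contains a uniform estimate for the function
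\be\label{f}
f(u)=\frac{(tu;q)_\infty}{(u;q)_\infty}=\prod_{j=0}^\infty\zeta(q^ju),\qquad \zeta(u)=\frac{1-tu}{1-u}.
\ee

\section{Constant terms attached to a quiver}

Let $Q$ be a finite quiver without oriented cycles, with vertex set $Q_0$, and let $d\in\N^{Q_0}$ be a nonzero dimension vector. We use the Euler form $\langle\cdot,\cdot\rangle$ and the notions of weight and semistability reviewed in Appendix~A.

Choose a set $I$ and a map $v:I\to Q_0$ whose fiber over each vertex $v$ has $d_v$ elements. A subset $S\subset I$ then has a dimension vector $e(S)\le d$. A weight $\theta\in\R^{Q_0}$ is also viewed as the vector $(\theta_{v(a)})_{a\in S}$. For $a\ne b$ in $I$ we let $n_{ab}=-1$ if $v(a)=v(b)$, and otherwise we let $n_{ab}$ be the number of arrows from $v(a)$ to $v(b)$. For disjoint subsets this gives
\be\label{nE}
\sum_{a\in S,\ b\in S'}n_{ab}=-\langle e(S),e(S')\rangle .
\ee
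For complex $q,t$ with $|q|,|t|<1$ we put
\be\label{D}
D_S(u)=\prod_{a,b\in S,\ a\ne b}f(u_a/u_b)^{n_{ab}},\qquad Z_S(\xi)=\CT\big[u^\xi D_S(u)\big],\quad \xi\in\Z^S .
\ee
To define the constant term, fix a weight $h$ with entries in $[0,1/\pi]$ such that $h_v>h_{v'}$ for every arrow $v\to v'$. Then $D_S$ is holomorphic near the tori $|u_a|=\exp(-yh_{v(a)})$, $y>0$, and $\CT$ is the mean value over any of them.

When $0<q<1$ and $t=q^g$ we write $Z(g;\theta)$ for $Z_I(\theta)$. For $g=1$ we have $f(u)=1/(1-u)$, so Weyl's integration formula gives
\be\label{Z1}
Z(1;\theta)=\dim\SI(d,\theta)\prod_v d_v!,
\ee
where $\SI(d,\theta)$ is the space of semi-invariants of weight $\theta$. Hence $Z(1;\theta)$ vanishes if $d$ is not $\theta$-semistable. We begin by extending this to all $q$ and $t$. The idea is to run Langton's algorithm for semistable reduction \cite{Lan75} on formal arcs of representations. Each step gains a power of $q$, and the algorithm never stops.

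\begin{proposition}\label{van}
Let $\theta$ be an integral weight such that $d$ is not $\theta$-semistable. Then $Z_I(\theta)=0$ for all $|q|,|t|<1$.
\end{proposition}

\begin{proof}
By homogeneity we may assume $\theta(d)=0$.

We use equivariant motivic Chern classes \cite{FRW21,AMSS24} in the following form. Let $W$ be a module over a torus. To each equivariant morphism $p:Y\to W$ is attached a class $\mC(Y)$ in the equivariant $K$-theory of $W$ with $t$ adjoined, that is, a Laurent polynomial on the torus with coefficients in $\Z[t]$. It is additive under decompositions of $Y$ into invariant locally closed subsets, and it equals $\sum_i(-t)^i[Rp_*\Omega^i_Y]$ when $Y$ is smooth and $p$ is proper. Suppose that a connected linear group containing the torus acts on $Y\to W$. By equivariant compactification and resolution, $Y$ is then an integral combination, modulo additivity, of smooth varieties that are projective over $W$ and carry the same group action. So it suffices to check the formulas below for such varieties. We set
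\[
\mathrm s(Y)=\mC(Y)/\mC(W),\qquad \mC(W)=\prod_\chi(1-t\chi),
\]
where $\chi$ runs over the characters of the coordinates on $W$. The class $\mathrm s(Y)$ does not change under pullback by an equivariant linear surjection $W'\to W$.

Let $\cR=\cR(d)$ and $G=\prod_vGL(d_v)$. The group $\cG=G(\C[[\varpi]])\rtimes\C^*$ acts on the jet space $\cR_m=\cR\otimes\C[\varpi]/\varpi^m$, $m\ge1$, with $\C^*$ rescaling $\varpi$. We take as our torus the product of $\C^*$ and the diagonal torus of $G$. The coordinates on $\cR_m$ have characters $q^ju_a/u_b$, where $0\le j<m$ and $v(a)\to v(b)$ is an arrow. For a variety $Y$ over some $\cR_m$, on which $\cG$ acts compatibly through a finite jet group, define
\[
Z[Y]=\CT\big[u^\theta D_I(u)\,\mathrm s(Y)\big].
\]
Then $Z[\cR_1]=Z_I(\theta)$. The denominator of $\mathrm s(Y)$ cancels against zeros of $D_I$. Moreover, $\mC(Y)$ contains no negative powers of $q$. Indeed, for $Y$ smooth and proper over $\cR_m$, localization expresses $\mC(Y)/\prod_\chi(1-\chi)$ as a sum of integrals over fixed components. There $q$ enters only through factors $\zeta(\chi'e^c)$, with $\chi'$ a nontrivial character and $c$ a Chern root, and these have finite limits as $q\to0$ for generic $u$. Hence $Z[Y]$ is holomorphic in $|q|<1$.

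We claim that every $Z[Y]$ is a finite sum of terms $q^nZ[\tilde Y]$ with $n\ge1$ and $\tilde Y$ of the same kind as $Y$. Iterating, we see that $Z[Y]$ vanishes to infinite order at $q=0$, so the claim implies the proposition.

To prove the claim, decompose $Y$ according to the Harder-Narasimhan type of the value $M(0)\in\cR$ of the jet. On each stratum the first step of the Harder-Narasimhan filtration defines an equivariant morphism to a product of Grassmannians $G/P$ \cite[Section~3]{Rei03}. Since no $M(0)$ is semistable, this subrepresentation has negative weight. We may therefore assume $Y=G\times_PY'$, where $P$ stabilizes the coordinate subspace $V_S$ of a subset $S\subset I$ with $\theta(e(S))<0$. Here $Y'$ lies over the linear space
\[
\cR_m^S=\{M\in\cR_m\mid M(0)\text{ preserves }V_S\},
\]
and it is acted on by the subgroup $\cG^S\subset\cG$ of elements that preserve $V_S$ at $\varpi=0$. Localization on $G/P$ shows that $\mathrm s(Y)$ is the sum of the Weyl group translates of
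\[
\mathrm s(Y')\prod_{a\in S,\ b\notin S}\zeta(u_a/u_b)^{-n_{ab}},
\]
one for each of the $n_S=\prod_v\binom{d_v}{e(S)_v}$ fixed points. Since $f(u)/\zeta(u)=f(qu)$, we obtain
\be\label{ZY}
Z[Y]=n_S\,\CT\big[u^\theta D^S(u)\,\mathrm s(Y')\big],
\ee
where $D^S$ arises from $D_I$ on replacing $f(u_a/u_b)$ by $f(qu_a/u_b)$ for $a\in S$, $b\notin S$.

Now let $T=I\setminus S$, and conjugate by the diagonal matrix equal to $1$ on $S$ and to $\varpi$ on $T$. This divides the matrix entries leading from $S$ to $T$ by $\varpi$ and multiplies the opposite ones by $\varpi$. It identifies $\cG^S$ with $\cG^T$, and its inverse gives an equivariant linear surjection $\cR_{m+1}^T\to\cR_m^S$. On the torus it is the substitution
\[
\tilde u_a=qu_a\quad(a\in S),\qquad \tilde u_b=u_b\quad(b\in T),
\]
under which $D^S(u)=D^T(\tilde u)$ and $u^\theta=q^{-\theta(e(S))}\tilde u^\theta$. No pole is crossed when we move the contour in \eqref{ZY} accordingly. Indeed, the denominators of the integrand are of the form $1-q^ju_a/u_b$ (arrows) or $1-tq^ju_a/u_b$ (equal vertices), with $j\ge1$ whenever $a\in S$, $b\in T$.

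Let $\tilde Y'$ be the pullback of $Y'$ to $\cR^T_{m+1}$, and let $\tilde Y=\cG\times_{\cG^T}\tilde Y'$, a variety over $\cR_{m+1}$. The derivation of \eqref{ZY} applies to $\tilde Y$ and $T$ as well. As $n_T=n_S$, it follows that $Z[Y]=q^{-\theta(e(S))}Z[\tilde Y]$, proving the claim.
\end{proof}

In the next section we also need exponents $\xi$ that are not weights.

\begin{corollary}\label{cone}
Suppose that every representation of dimension $e(S)$ has a subrepresentation of dimension $e'$. Then $Z_S$ vanishes at the integral points of an open cone $\cO\subset\R^S$, independent of $q$ and $t$. This cone contains the weights $\theta$ with $\theta(e')<0$, and it is stable under addition of weights $\theta$ with $\theta(e')\le0$.
\end{corollary}

\begin{proof}
Write $\xi=\theta+\xi'$, where $\theta_v$ is the minimum of the $\xi_a$ with $v(a)=v$. Let $\cO$ be defined by $\theta(e')+\sum_a\xi'_a<0$. Only the vanishing needs proof.

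By symmetry of $D_S$ we may replace $u^{\xi'}$ by its symmetrization over the variables at each vertex. Define polynomials $g_n^v$ by
\[
\sum_{n\ge0}g_n^v(u)y^{-n}=\prod_{v(a)=v}f(u_a/y)=\exp\Big(\sum_{n\ge1}\frac{1-t^n}{1-q^n}\frac{y^{-n}}n\sum_{v(a)=v}u_a^n\Big).
\]
They generate the symmetric polynomials at $v$. Hence $Z_S(\xi)$ is a linear combination of terms $\CT[u^\theta D_S\prod_ig_{n_i}^{v_i}]$ with $\sum_in_i=\sum_a\xi'_a$. Such a term is the constant term \eqref{D} of a larger quiver, having for each $i$ a new sink of dimension $1$ and weight $n_i$, with one arrow from $v_i$. In any representation of this quiver, a subrepresentation of dimension $e'$ together with all new sinks has weight $\theta(e')+\sum_in_i<0$. So Proposition~\ref{van} applies.
\end{proof}

\section{Positivity near the free coupling}

From now on $0<q<1$ and $t=q^g$, with $g$ complex and $|g-1|\le\varepsilon\le1/2$. All implied constants depend only on $Q$ and $d$, and on orders of derivatives where these occur. By Lemma~\ref{fb}, the size of $f(e^{i\sigma})$ is $w(|\sigma|)$, where
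\be\label{w}
w(r)=r^{-1}(r+1-q)^{1-\re g}.
\ee
The function $w$ is decreasing, and
\be\label{wlog}
\Big|\frac{d\ln w}{d\ln r}+1\Big|\le\varepsilon .
\ee

We first separate the scales present in a weight. Fix a finite complete unimodular fan in $\R^{Q_0}$ that refines the arrangement of hyperplanes $\theta(e)=0$, $0\ne e\le d$. Every integral weight can be written as
\be\label{dec}
\theta=R_1\eta_1+\dots+R_l\eta_l,\qquad R_1\ge\dots\ge R_l\ge1,\quad R_j\in\Z,
\ee
where $\eta_1,\dots,\eta_l$ are the primitive generators of a cone of the fan. There are finitely many such sequences of generators. For each $e\le d$ the integers $\eta_j(e)$ are all nonnegative or all nonpositive. We set
\[
\omega_j=\eta_1+\dots+\eta_j,\qquad r_j=1/R_j,\qquad \omega_0=0,\qquad r_{l+1}=\infty .
\]
The weights $\theta$ and $\omega_l$ define the same stable and semistable representations in dimensions $e\le d$.

Next we define the majorants. If $e$ is $\omega_j$-semistable, let $m_j(e)$, $s_j(e)$ and $\delta_j(e)$ be the numbers \eqref{type} for its generic $\omega_j$-type. In particular, $s_0(e)=|e|=\sum_ve_v$, and $m_0(e(S))$ is the sum of the $n_{ab}$ over $a\neq b$ in $S$. If $e$ is not $\omega_j$-semistable, put
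\[
m_j(e)=0,\qquad s_j(e)=-L(|d|+1-|e|),
\]
where $L$ is a large integer. Let $B_e$ be the continuous function on $(0,\infty)$ given by
\be\label{B}
B_e(r)=b_j(e)\,w(r)^{m_j(e)}r^{s_j(e)},\qquad r_j\le r\le r_{j+1},\quad 0\le j\le l,
\ee
with $r_0=0$ and $b_0(e)=1$. Continuity determines the other constants $b_j(e)$. The ratio $B_e(r')/B_e(r)$ is bounded by a fixed power of $\max(r/r',r'/r)$.

\begin{lemma}\label{sub}
We can choose $L$ and $\varepsilon>0$, depending only on $Q$ and $d$, such that for $e=e'+e''\le d$ with $e',e''\ne0$ we have
\be\label{subm}
w(r)^{-\langle e',e''\rangle-\langle e'',e'\rangle}B_{e'}(r)B_{e''}(r)\le B_e(r),\qquad r>0 .
\ee
If $l\ge1$ and $e$ is $\theta$-stable, the right-hand side can be multiplied by $(r_l/r)^{1/2}$ for $r\ge r_l$.
\end{lemma}

\begin{proof}
The quotient of the left-hand side by the right-hand side equals $1$ for $r\le r_1$. On $[r_j,r_{j+1}]$ it is proportional to $w^mr^s$, with $m$ bounded independently of $L$. We assert that either $m=s=0$ or $s-m\le-1$.

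If $e'$ and $e''$ are both $\omega_j$-semistable, the union of their generic types is a type of $e$. If it is the generic one, then $m=s=0$. Otherwise $s-m\le-1$ by \eqref{sm} and Lemma~\ref{types}. If $e'$ or $e''$ is not $\omega_j$-semistable, then $s-m\le-1$ for large $L$, since $|e'|,|e''|<|e|$. This proves the assertion.

By \eqref{wlog}, for small $\varepsilon$ the quotient is thus either constant on $[r_j,r_{j+1}]$ or decreases at least as fast as $r^{-1/2}$. When $e$ is $\omega_l$-stable its generic type has one member, so the second alternative holds for $j=l$.
\end{proof}

We now put $u_a=e^{i\sigma_a}$ and regard $D_S$ as a distribution on $(\R/2\pi\Z)^S$, namely the limit of $D_S(\sigma+iyh)$ as $y\downarrow0$. The existence of this limit is part of the next proof. We pair distributions and functions by the normalized Haar measure, writing $(U,\psi)$, and $|\sigma_a|$ denotes the distance to $2\pi\Z$. An \emph{$r$-bump of order $K$} is a smooth function $\psi$ supported in $\{\max_a|\sigma_a|\le r\}$ and satisfying $|\partial^\gamma\psi|\le r^{-|\gamma|}$ for $|\gamma|\le K$. The constant function $1$ is a $\pi$-bump.

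\begin{proposition}\label{bound}
There are $K$ and $C$, depending only on $Q$ and $d$, such that
\be\label{est}
\big|\big(e^{i\theta\cdot\sigma}D_S,\psi\big)\big|\le C\,B_{e(S)}(r)
\ee
for all nonempty $S\subset I$, all integral weights $\theta$, all $q\in(0,1)$ and $|g-1|\le\varepsilon$, and all $r$-bumps $\psi$ of order $K$ with $0<r\le\pi$.
\end{proposition}

\begin{proof}
We use induction on $|S|$ and, for fixed $S$, on the number $l$ in \eqref{dec}. The constants $K$ and $C$ increase at each of these finitely many steps. Write $e=e(S)$ and $U=e^{i\theta\cdot\sigma}D_S$. Under a simultaneous rotation of all variables by an angle $\vartheta$, the distribution $U$ is multiplied by $e^{i\theta(e)\vartheta}$. Scales that exceed $\pi$ by a bounded factor are tacitly replaced by $\pi$.

First let $l=0$, so that $\theta=0$. Put $\Phi(y)=(D_S(\cdot+iyh),\psi)$ for $0<y\le r$. By Lemma~\ref{fb}, on the support of $\psi$ each factor $f$ is $O(w(y))$ and each factor $1/f$ is $O(1/w(r))$. A derivative in $y$ can be moved to $\psi$ as a derivative in the direction $h$. Hence
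\[
|\Phi^{(n)}(y)|\lesssim r^{-n}(r/y)^{M}w(r)^{m_0(e)}r^{|e|},
\]
with $M$ independent of $n$. Taylor's formula at $y=r$, with integral remainder of order $n>M+1$, shows that $\Phi(0+)$ exists and satisfies \eqref{est}.

Let $l\ge1$. For $r\le r_l$ the function $e^{iR_l\eta_l\cdot\sigma}\psi$ is a bounded multiple of an $r$-bump. Also, $B_e(r)$ is the same for $\theta$ and $\theta-R_l\eta_l$. Thus \eqref{est} follows by induction, and we may assume $r\ge r_l$.

Choose $a_0\in S$, and put $\tau_a=\sigma_a-\sigma_{a_0}$ and $|\tau|=\max_a|\tau_a|$. In what follows $r'$ runs over the numbers $2^nr_l\le4\pi$, $n\ge0$. Let $\Omega(r')$ be the tube $|\tau|\le r_l$ for $r'=r_l$, and the shell $r'/4\le|\tau|\le r'$ otherwise. Suppose that $\chi$ is supported in $\Omega(r')\cap\{|\sigma_{a_0}|\le\ell\}$ and that $|\partial^\gamma\chi|\le r'^{-|\gamma|}$ up to a sufficiently high order. We claim that
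\be\label{shell}
|(U,\chi)|\lesssim(1+\ell/r')B_e(r'),
\ee
with an additional factor $(r_l/r')^{1/2}$ when $e$ is $\theta$-stable.

To see this, split $\chi$ smoothly into $O(1+\ell/r')$ pieces supported in cubes of side $cr'$, with $c$ small. After a rotation, each piece is a bounded multiple of an $r'$-bump. For $r'=r_l$ we have already estimated such a piece. In a cube that meets a shell, the numbers $|\tau_a|$ have a gap comparable to $r'$. So there is a splitting $S=S'\sqcup S''$ into nonempty sets with $|\sigma_a-\sigma_b|\asymp r'$ for $a\in S'$, $b\in S''$. On this cube $D_S$ equals $D_{S'}\otimes D_{S''}$ times a smooth function. By \eqref{nE} and \eqref{fder}, the derivatives of order $n$ of this function are
\[
O\big(w(r')^{-\langle e',e''\rangle-\langle e'',e'\rangle}r'^{-n}\big),\qquad e'=e(S'),\quad e''=e(S'').
\]
We apply the induction hypothesis successively to $S'$ and $S''$, and then Lemma~\ref{sub}. This proves the claim.

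A dyadic partition of unity in $\tau$ now gives
\be\label{crude}
|(U,\psi)|\lesssim r\sum_{r_l\le r'\le8r}B_e(r')/r',
\ee
again with the factors $(r_l/r')^{1/2}$ if $e$ is $\theta$-stable. By Lemma~\ref{types} there are four cases to consider, and \eqref{crude} suffices for the first three.

\smallskip
(1) \emph{$\theta(e)\ne0$.} Then $B_e$ is proportional to a negative power of $r$ on $[r_l,\infty)$, so \eqref{crude} is $O((r/r_l)B_e(r_l))$. Furthermore $|\theta(e)|\ge R_l$. Each integration by parts along the simultaneous rotations therefore gains a factor $r_l/r$, and $1-s_l(e)$ of them give \eqref{est}.

\smallskip
(2) \emph{$e$ is $\theta$-stable.} Then $B_e(r')/r'$ is constant on $[r_l,\infty)$, and the factors $(r_l/r')^{1/2}$ have a bounded sum.

\smallskip
(3) \emph{$e$ is $\theta$-semistable, $s_l(e)\ge2$ and $m_l(e)\le0$.} Then $B_e(r')/r'^2$ is nondecreasing on $[r_l,\infty)$, so the sum in \eqref{crude} is $O(B_e(r)/r)$.

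\smallskip
(4) \emph{$\theta(e)=0$, and all representations of dimension $e$ have a subrepresentation of a dimension $e'$ that is not proportional to $e$ and satisfies $\theta(e')\le0$.} Here the small scales may dominate \eqref{crude}, and we cancel them by means of Corollary~\ref{cone}. There is a weight that vanishes on $e$ and is negative on $e'$. Hence
\[
\cO_0=\cO\cap\Big\{\sum_a\xi_a=0\Big\}
\]
is a nonempty open cone in the space dual to the variables $\tau$. Since $\theta+\cO\subset\cO$, the distribution $U$ annihilates all trigonometric polynomials with frequencies in $\cO_0$.

As $U$ is rotation invariant, we may replace $\psi$ by its rotation average $\bar\psi(\tau)$. This function is supported in $|\tau|\le2r$ and obeys $|\partial^\gamma\bar\psi|\lesssim r^{1-|\gamma|}$. Fix a large integer $J$ and a nonzero, nonnegative function $\kappa\in C_0^\infty(\cO_0)$. With $R=R_*/r$ and $R_*$ a large constant, put
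\[
H(\tau)=\sum_\xi\kappa(\xi/R)e^{i\xi\cdot\sigma}\Big/\sum_\xi\kappa(\xi/R),
\]
the sums being over the integral points of $\cO_0$. Then $H(0)=1$, and Poisson summation gives $|\partial^\gamma H|\lesssim r^{-|\gamma|}(1+|\tau|/r)^{-M}$ for every fixed $M$.

Let $p$ be the polynomial of degree less than $J$ in the variables $e^{i\tau_a}-1$, $a\neq a_0$, for which $\bar\psi-pH$ vanishes to order $J$ at $\tau=0$. Its coefficients in degree $n$ are $O(r^{1-n})$. If $R_*$ is large enough, all frequencies of $pH$ lie in $\cO_0$, so that
\[
(U,\psi)=(U,\bar\psi-pH).
\]
On $\Omega(r')$ we have
\[
|\partial^\gamma(\bar\psi-pH)|\lesssim r\,\min(r'/r,r/r')^J\,r'^{-|\gamma|}.
\]
This follows from Taylor's formula for $r'\le8r$, and from the decay of $H$ for $r'>8r$. Using \eqref{shell} with $\ell=\pi$, we conclude that
\[
|(U,\psi)|\lesssim r\sum_{r'}\min(r'/r,r/r')^J\,B_e(r')/r'.
\]
For $J$ large this is $O(B_e(r))$, which completes the induction.
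\end{proof}

Assume now that $d$ is $\theta$-semistable. Then it is $\omega_j$-semistable for all $j$, and \eqref{B} gives
\be\label{Bpi}
B_d(\pi)\asymp\Lambda(\theta,q)^{\re g-1}\prod_{j=1}^lR_j^{\delta_j(d)-\delta_{j-1}(d)},
\ee
where we used \eqref{sm} and put
\be\label{Lam}
\Lambda(\theta,q)=\prod_{j=1}^l\big(R_j^{-1}+1-q\big)^{m_j(d)-m_{j-1}(d)} .
\ee
By \eqref{Z1} and Lemma~\ref{low}, the product in \eqref{Bpi} is $O(Z(1;\theta))$. Taking $S=I$ and $\psi=1$ in Proposition~\ref{bound}, we see that
\[
g\mapsto\frac{Z(g;\theta)}{Z(1;\theta)\Lambda(\theta,q)^{g-1}}
\]
is bounded on the disc $|g-1|\le\varepsilon$, uniformly in $\theta$ and $q$. This function is holomorphic and equals $1$ at the center, so Schwarz's lemma applies to its difference from $1$. If $d$ is not $\theta$-semistable, $Z(g;\theta)$ vanishes for all $g$ by Proposition~\ref{van}. Since $Z(g;\theta)$ is real for real $g$, we arrive at the central result of the paper.

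\begin{theorem}\label{quiv}
For every quiver $Q$ without oriented cycles and every dimension vector $d$ there are $\varepsilon,C>0$ such that
\be\label{two}
\big|\Lambda(\theta,q)^{1-g}Z(g;\theta)-Z(1;\theta)\big|\le C|g-1|\,Z(1;\theta)
\ee
for all integral weights $\theta$, all $q\in(0,1)$ and all complex $g$ with $|g-1|\le\varepsilon$. In particular, for real $g$ with $|g-1|\le\min(\varepsilon,1/2C)$ we have $Z(g;\theta)\ge0$, with strict inequality if and only if $Z(1;\theta)>0$.
\end{theorem}

\section{An application to the Macdonald and Jack polynomials}

It remains to recognize the coefficients \eqref{LR} as constant terms of the above kind. We use the integral representation of the Macdonald polynomials from \cite{AOS96}. The resulting quiver is the one employed by Derksen and Weyman \cite{DW00} for Schur polynomials.

Let $0<q,t<1$ and $\Delta_n(u)=\prod_{1\le a\ne b\le n}f(u_a/u_b)^{-1}$. By \cite[VI.4, VI.9]{Mac95}, the $P_\lambda$ in $n$ variables are orthogonal on the unit torus for the weight $\Delta_n\ge0$, and
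\[
\prod_{a,b}f(u_ay_b)=\sum_\lambda b_\lambda P_\lambda(u)P_\lambda(y),\qquad b_\lambda>0,
\]
the sum being over partitions. For a partition $\lambda$ with fewer than $n$ parts it follows that
\be\label{rec}
\CT_y\Big[\Delta_{n-1}(y)P_\lambda(y)\prod_{a=1}^n\prod_{b=1}^{n-1}f(u_a/y_b)\Big],\qquad |u_a|<|y_b|,
\ee
is a positive multiple of $P_\lambda(u_1,\dots,u_n)$. Adding $1$ to all parts of $\lambda$ multiplies $P_\lambda$ by $u_1\cdots u_n$. Finally, $P_\nu(u^{-1})=P_{\nu^*}(u)$ with $\nu^*=(-\nu_N,\dots,-\nu_1)$. Hence $c_{\lambda\mu}^\nu(q,t)$ is a positive multiple of $\CT[\Delta_NP_\lambda P_\mu P_{\nu^*}]$.

We iterate \eqref{rec} for each of the three factors. This leads to the quiver with a central vertex of dimension $N$ and three legs
\[
N\longrightarrow N-1\longrightarrow\cdots\longrightarrow1,
\]
where the numbers are the dimensions. The weight $\theta$ equals $\lambda_N+\mu_N+\nu^*_N$ at the center. At the three leg vertices of dimension $j$ it equals $\lambda_j-\lambda_{j+1}$, $\mu_j-\mu_{j+1}$ and $\nu^*_j-\nu^*_{j+1}$. We obtain
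\be\label{cZ}
c_{\lambda\mu}^\nu(q,q^g)=A\,Z(g;\theta),\qquad A>0 .
\ee
Here $1/A$ is a finite product of coefficients $b_\kappa$ and squared norms. As $q\to1$ with $g,\lambda,\mu,\nu$ fixed, these tend to their Jack counterparts \cite[VI.10]{Mac95}, so $A$ has a positive limit. By \eqref{Lam}, so has $\Lambda(\theta,q)$. The quiver and its dimension vector depend only on $N$. Theorem~\ref{quiv} therefore yields the following.

\begin{theorem}\label{mac}
For every $N$ there exists $\varepsilon_N>0$ with the following property. If $g\in[1-\varepsilon_N,1+\varepsilon_N]$, $q\in(0,1)$ and $\lambda,\mu,\nu\in C_N\cap\Z^N$, then
\[
c_{\lambda\mu}^\nu(q,q^g)\ge0,
\]
with strict inequality if and only if $c_{\lambda\mu}^\nu>0$. The same is true for the structure constants of the Jack polynomials $P^{(g)}_\lambda$ in $N$ variables.
\end{theorem}

\section{Nonrelativistic limit formulas}

The limit transitions in this section are of a known type, cf.~\cite{GM20,RV04}. Positivity supplies the compactness needed to carry them out for measures. We fix $g$ with $|g-1|\le\varepsilon_N$, and put $\rho_j=(N+1)/2-j$.

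We need two properties of $\phi$. First, it interpolates the Jack polynomials \cite{BO93}:
\be\label{int}
\phi(g;\kappa+g\rho,x)=P^{(g)}_\kappa(e^{x})/P^{(g)}_\kappa(1,\dots,1),\qquad\kappa\in C_N\cap\Z^N .
\ee
Second, it is entire in $k$, and by \cite[Proposition~6.1]{Opd95} it satisfies
\be\label{Op}
|\phi(g;k,x)|\le\sqrt{N!}\,\exp(\|\re k\|\,\|x\|),\qquad x\in\R^N .
\ee
We denote by $\cH(x,y)\subset C_N$ the Horn polytope. It is the set of spectra of $X+Y$, where $X$ and $Y$ are Hermitian matrices with spectra $x$ and $y$. If $c_{\lambda\mu}^\nu>0$, then $\nu\in\cH(\lambda,\mu)$, cf.~\cite{Ful00}.

The numbers $P_\lambda(t^\rho)$ are positive. By Theorem~\ref{mac}, the polynomials $\hat P_\lambda=P_\lambda/P_\lambda(t^\rho)$ thus satisfy $\hat P_\lambda\hat P_\mu=\sum_\nu p_\nu\hat P_\nu$, where $(p_\nu)$ is a probability distribution on $\cH(\lambda,\mu)$. We evaluate this at $q^\kappa t^\rho$ and use the self-duality $\hat P_\lambda(q^\kappa t^\rho)=\hat P_\kappa(q^\lambda t^\rho)$ from \cite[VI.6]{Mac95}. The result is
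\be\label{dual}
\hat P_\kappa(q^\lambda t^\rho)\hat P_\kappa(q^\mu t^\rho)=\sum_\nu p_\nu\hat P_\kappa(q^\nu t^\rho).
\ee

\begin{theorem}\label{HO}
Let $|g-1|\le\varepsilon_N$ and $x,y\in C_N$. There is a unique compactly supported probability measure $m_{x,y}$ on $C_N$ such that
\[
\phi(g;k,x)\phi(g;k,y)=\int_{C_N}\phi(g;k,z)\,dm_{x,y}(z),\qquad k\in\C^N .
\]
It is supported in $\cH(x,y)$ and depends weakly continuously on $(x,y)$. The rule $\delta_x*\delta_y=m_{x,y}$ defines a commutative and associative convolution of probability measures on $C_N$.
\end{theorem}

\begin{proof}
In \eqref{dual} take $q=e^{-1/n}$, $t=q^g$, $\lambda=\lfloor nx\rfloor$ and $\mu=\lfloor ny\rfloor$. The probability measures $\sum_\nu p_\nu\delta_{\nu/n}$ live on a fixed compact set. Along a subsequence they converge to a probability measure $m_{x,y}$ supported in $\cH(x,y)$. For fixed $\kappa$, the coefficients of $\hat P_\kappa$ converge to those of the normalized Jack polynomial. Replacing $\kappa$ by $\kappa^*$ and using \eqref{int}, we obtain the product formula for all $k\in g\rho+(C_N\cap\Z^N)$.

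The difference of the two sides is entire in $k$ and is $O(\exp(C\|\re k\|))$ by \eqref{Op}. Write $k=g\rho+\sum_jn_j(1^j,0^{N-j})$. The difference vanishes for $(n_1,\dots,n_N)\in\N^N$, so it vanishes identically by Carlson's theorem, applied to one variable at a time.

The functions \eqref{int} span the symmetric Laurent polynomials in $e^x$, which are dense in the continuous functions on any compact subset of $C_N$. This gives uniqueness. Continuity, commutativity and associativity follow by testing against the same functions.
\end{proof}

The eigenfunction of the rational Calogero-Moser system is the multivariate Bessel function
\be\label{Blim}
{\cal B}(g;k,x)=\lim_{n\to\infty}\phi(g;nk,x/n),
\ee
where the limit is locally uniform, cf.~\cite{RV04}.

\begin{theorem}\label{Bes}
Let $|g-1|\le\varepsilon_N$ and $x,y\in C_N$. There is a probability measure $m^0_{x,y}$ on $\cH(x,y)$ such that
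\[
{\cal B}(g;k,x){\cal B}(g;k,y)=\int{\cal B}(g;k,z)\,dm^0_{x,y}(z),\qquad k\in\C^N .
\]
\end{theorem}

\begin{proof}
The images of the measures $m_{x/n,y/n}$ under $z\mapsto nz$ are supported in $\cH(x,y)$. By \eqref{Blim}, any weak limit point has the required property.
\end{proof}

In the notation of \cite{GM20}, $m^0_{x,y}$ is the law of $x\boxplus_\beta y$, and the image of $m_{x,y}$ under $z\mapsto e^z$ is the law of $e^x\boxtimes_\beta e^y$. For general $\beta$ these are defined there only as distributions. Theorems~\ref{HO} and~\ref{Bes} show that they are probability measures for all spectra of size $N$ when $|\beta-2|\le2\varepsilon_N$.

\appendix

\section{Semistable representations}

In this appendix we fix our conventions for quivers and prove two lemmas used in Section~3. The quiver $Q$ has no oriented cycles. Its Euler form is
\[
\langle e,e'\rangle=\sum_ve_ve'_v-\sum_{v\to v'}e_ve'_{v'} .
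\]
The complex representations of dimension $e$ form a vector space $\cR(e)$, on which $\prod_vGL(e_v)$ acts. A \emph{weight} is a vector $\theta\in\R^{Q_0}$, and $\theta(e)=\sum_v\theta_ve_v$. A representation of dimension $e\ne0$ is $\theta$-\emph{semistable} if $\theta(e)=0$ and $\theta(e')\ge0$ for the dimensions $e'$ of its proper nonzero subrepresentations. It is $\theta$-\emph{stable} if these inequalities are strict. We call $e$ semistable or stable if such a representation exists. For integral $\theta$, let $\SI(e,\theta)$ be the space of polynomials $F$ on $\cR(e)$ with $F(\gamma M)=\prod_v(\det\gamma_v)^{\theta_v}F(M)$.

The following facts are due to King \cite{Kin94}. The vector $e$ is $\theta$-semistable if and only if $\SI(e,n\theta)\ne0$ for some $n\ge1$. A semistable representation has a Jordan-H\"older filtration with stable factors. The irreducible projective variety
\[
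X_\theta(e)={\rm Proj}\bigoplus_{n\ge0}\SI(e,n\theta)
\]
parametrizes the direct sums of stable representations of total dimension $e$. Its stable locus is open, and has dimension $1-\langle e,e\rangle$ if it is not empty. We also need the saturation theorem of Derksen and Weyman \cite{DW00}: if $\SI(e,n\theta)\ne0$ for some $n\ge1$, then $\SI(e,\theta)\ne0$.

A $\theta$-\emph{type} of $e$ is a multiset $\{e_1,\dots,e_s\}$ of $\theta$-stable vectors with sum $e$. We attach to it the numbers
\be\label{type}
s,\qquad m=-\sum_{i\ne j}\langle e_i,e_j\rangle,\qquad\delta=\sum_i\big(1-\langle e_i,e_i\rangle\big),
\ee
which are related by
\be\label{sm}
s-m=\delta+\langle e,e\rangle .
\ee
For $\theta=0$ the stable representations are the one-dimensional ones, so there is a single type, with $s=|e|$ and $\delta=0$.

\begin{lemma}\label{types}
Let $\theta$ be an integral weight with $\theta(e)=0$. If $e$ is $\theta$-semistable, exactly one type has $\delta=\dim X_\theta(e)$, and all others have smaller $\delta$. We call it the generic type. Whether or not $e$ is $\theta$-semistable, at least one of the following holds:
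\begin{itemize}
\item[(a)] $e$ is $\theta$-stable, and its generic type is $\{e\}$;
\item[(b)] $e$ is $\theta$-semistable, and its generic type has $s\ge2$ and $m\le0$;
\item[(c)] there is a vector $e'$, not proportional to $e$ and with $\theta(e')\le0$, such that every representation of dimension $e$ has a subrepresentation of dimension $e'$.
\end{itemize}
\end{lemma}

\begin{proof}
The points of $X_\theta(e)$ of a given type form the image of a product of stable loci under a morphism with finite fibers. This is a constructible set of dimension $\delta$. These finitely many sets partition an irreducible variety, whence the first assertion.

The representations having a subrepresentation of dimension $e'$ form a closed subset of $\cR(e)$. It is the image of a vector bundle over a product of Grassmannians, whose total space has dimension $\dim\cR(e)+\langle e',e-e'\rangle$. If $e$ is not semistable, the closed subsets with $\theta(e')<0$ cover $\cR(e)$. One of them is then the whole space, and (c) holds.

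Let $e$ be semistable, and suppose that (a) and (c) fail. The generic type has $s\ge2$. For some ordering $e_1,\dots,e_s$ of it, the representations having a Jordan-H\"older filtration in this order are dense. So all representations have subrepresentations of the dimensions $e_1+\dots+e_i$. As (c) fails, all $e_i$ are positive multiples of $e$. The dimension count gives $\langle e_1,e-e_1\rangle\ge0$. Hence $\langle e,e\rangle\ge0$ and $m\le0$.
\end{proof}

\begin{lemma}\label{low}
Let $\theta$ be given by \eqref{dec}, and assume that $d$ is $\theta$-semistable. With $\delta_j=\dim X_{\omega_j}(d)$ we have
\[
\dim\SI(d,\theta)\ge c\prod_{j=1}^lR_j^{\delta_j-\delta_{j-1}},
\]
where $c>0$ depends only on $Q$, $d$ and the fan.
\end{lemma}

\begin{proof}
By the choice of the fan, a $\theta$-semistable representation is $\eta_j$-semistable for each $j$. By saturation, every nonnegative integral combination of the $\eta_j$ is therefore the weight of a nonzero semi-invariant.

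The function field $K_j$ of $X_{\omega_j}(d)$ consists of the quotients of two semi-invariants of the same weight in $\N\omega_j$. Multiplying numerator and denominator by a power of a semi-invariant of weight $\eta_j$, we see that $K_{j-1}\subset K_j$. Choose a transcendence basis of $K_l$ adapted to the chain $\C=K_0\subset\dots\subset K_l$. Its $\delta_j-\delta_{j-1}$ elements at level $j$ can be written as $F_{j,i}/F_j$, with $F_{j,i},F_j\in\SI(d,M\omega_j)$. Here $M$ does not depend on $R_1,\dots,R_l$.

Put $n_j=\lfloor R_j/(lM)\rfloor$. Since $R_1\ge\dots\ge R_l$, the weight $\theta-M\sum_jn_j\omega_j$ is a nonnegative integral combination of the $\eta_j$. Let $F\ne0$ be a semi-invariant of this weight. Multiply $F\prod_jF_j^{n_j}$ by the monomials in the transcendence basis that have degree at most $n_j$ at each level $j$. This gives $\prod_j\binom{n_j+\delta_j-\delta_{j-1}}{n_j}$ linearly independent elements of $\SI(d,\theta)$, and the lemma follows.
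\end{proof}

\section{Uniform bounds on the function $f$}

Here we estimate the function \eqref{f} in terms of \eqref{w}, uniformly up to the limit $q\to1$.

\begin{lemma}\label{fb}
Let $0<q<1$, $|g-1|\le1/2$ and $t=q^g$. With absolute implied constants we have
\be\label{fsize}
|f(e^{-y})|\asymp w(|y|),\qquad 0<|y|\le4,\quad\re y\ge-|y|/16 .
\ee
Consequently, for every $n\ge0$,
\be\label{fder}
\big|\partial_\sigma^n\,f(e^{i\sigma})^{\pm1}\big|\le C_n\,w(|\sigma|)^{\pm1}|\sigma|^{-n},\qquad0<|\sigma|\le\pi .
\ee
\end{lemma}

\begin{proof}
Write $f(u)=F(u)/(1-u)$ with $F(u)=(tu;q)_\infty/(qu;q)_\infty$. Since $|1-e^{-y}|\asymp|y|$, we must show that $|F(e^{-y})|\asymp(|y|+1-q)^{1-\re g}$. If $q\le1/e$, then $|te^{-y}|$ and $|qe^{-y}|$ are at most $e^{-1/4}$, and both sides are comparable to $1$.

Let $q=e^{-b}$ with $0<b<1$, and put $E(y)=\ln(1-e^{-y})$. On the region $|\arg y|\le2\pi/3$, $|\im y|\le5$, this function is holomorphic, has bounded imaginary part, and satisfies $E''(y)=O(|y|^{-2})$. For $n\ge0$ and $s$ in the convex hull of $1$, $2$ and $g$, the point $y+(n+s)b$ lies in this region and has modulus comparable to $|y|+(n+1)b$. By Taylor's formula,
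\begin{multline*}
E(y+(n+g)b)-E(y+(n+1)b)\\
=(g-1)\big[E(y+(n+2)b)-E(y+(n+1)b)\big]+O\big((n+1)^{-2}\big).
\end{multline*}
Summing over $n$ gives $\ln F(e^{-y})=(1-g)E(y+b)+O(1)$. As $|1-e^{-y-b}|\asymp|y|+1-q$, this proves \eqref{fsize}. Cauchy's estimates on the disc with center $-i\sigma$ and radius $|\sigma|/32$ then yield \eqref{fder}.
\end{proof}

\end{document}
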